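\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{qn}{Question}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Push}{\mathrm{Push}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bs}{\mathbin{\natural}}

\title{Vanishing cycles and monodromy on projective surfaces with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\LL$ be a $5$-jet ample line bundle on a smooth projective surface $X$. With no assumption on $\pi_1X$, we determine the vanishing cycles and the monodromy group $\Gamma$ of the family of smooth curves in $|\LL|$. The vanishing cycles form one component of a graph of curves defined by a homotopy condition. If $\pi_1X$ is virtually polycyclic and the genus is large, this graph is connected and $\Gamma$ is cut out by a bordism invariant. In particular, for large powers of an ample bundle, $\Gamma$ has finite index in the mapping class group if and only if $\pi_1X$ is finite. We also find surfaces on which the graph is disconnected for every such $\LL$.
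\end{abstract}

\section{Introduction}
Let $X$ be a smooth complex projective surface and put $G=\pi_1X$. A line bundle $\LL$ is \emph{$k$-jet ample} if $H^0(X,\LL)\to\bigoplus_j\LL/\mathfrak m_{p_j}^{k_j}\LL$ is onto whenever the $p_j$ are distinct points and $\sum k_j=k+1$. Large powers of an ample bundle have this property. Let $U(X,\LL)\subseteq\PP H^0(X,\LL)$ be the space of smooth curves, let $C$ be one of them, of genus $g$, and let $i:C\to X$ be the inclusion. We write $\Gamma=\Gamma(X,\LL)\subseteq\Mod(C)$ for the image of the monodromy representation of $\pi_1U(X,\LL)$.

Let $P$ be the complement of the zero section in $(K_X\otimes\LL)^{-1}$ and put $\hat G=\pi_1P$. The class $z$ of a fibre is central, and $\hat G/\langle z\rangle=G$. We write $\langle z\rangle=\ZZ/r$, allowing $r=0$. Let $UC$ be the space of nonzero tangent vectors of $C$. By adjunction $UC\cong P|_C$, so by the Lefschetz theorem we have a surjection
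$$\psi:\pi_1(UC)\to\hat G.$$
An oriented simple closed curve $a\subseteq C$ has a tangent lift $\vec a$ in $UC$. We call $a$ \emph{null} if it is trivial in $G$. Then $\psi(\vec a)=z^{\phi(a)}$ for a \emph{winding number} $\phi(a)\in\ZZ/r$. Two simple closed curves are \emph{dual} if they meet once, transversally.

\begin{defn}
A simple closed curve $a$ is \emph{admissible} if it is null, $\phi(a)=0$, and $a$ has a null dual. The graph $\Ac(C)$ has the isotopy classes of admissible curves as vertices, with dual curves joined by an edge.
\end{defn}

We prove three theorems.

\begin{thm}\label{main}
Let $\LL$ be $5$-jet ample. The vanishing cycles form a connected component of $\Ac(C)$. If $v$ is any one vanishing cycle, then $\Gamma$ is generated by the Dehn twists about $v$ and about the admissible curves dual to $v$.
\end{thm}

So $\Gamma$ is determined by $\psi$ and a single vanishing cycle. For many groups $\psi$ alone suffices. Let $C^1$ be $C$ minus an open disc, and let $M\subseteq\Mod(C^1)$ be the stabilizer of $\psi$, with basepoint on the boundary. Factor the classifying map of $(K_X\otimes\LL)^{-1}$ as $X\to B\xrightarrow{\theta}BSO(2)$, where $\theta$ is the Moore--Postnikov stage with fibre $K(\hat G,1)$. Let $MT\theta$ be the Thom spectrum of the negative of the bundle classified by $\theta$. The Pontryagin--Thom construction gives a homomorphism from $M$ to the bordism group $\pi_1MT\theta$. Let $\Theta$ be the subgroup generated by the images of twists about admissible curves.

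\begin{thm}\label{poly}
Let $G$ be virtually polycyclic, for instance finite or abelian. There is a constant $g_0$, depending only on $G$, such that if $\LL$ is $5$-jet ample and $g\ge g_0$, then:
\begin{enumerate}
\item The vanishing cycles are exactly the admissible curves.
\item The map $M\to\pi_1(MT\theta)/\Theta$ is onto, and $\Gamma$ is the image of its kernel in $\Mod(C)$.
\end{enumerate}
If $G$ is trivial, (1) needs no hypothesis on $g$.
\end{thm}

One might expect (1) to hold for every $X$ once $\LL$ is ample enough. It does not.

\begin{thm}\label{counter}
Let $\Delta$ be the $(2,3,7)$ triangle group. There are surfaces $X$ with $\pi_1X\cong\Delta\times\Delta$. For each of them, and for every $5$-jet ample $\LL$, some admissible curve in $C$ is not a vanishing cycle.
\end{thm}

\begin{cor}\label{cor1}
Let $\LL$ be ample and $n\gg0$. Then $\Gamma(X,\LL^{\otimes n})$ has finite index in the mapping class group if and only if $\pi_1X$ is finite.
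\end{cor}

\begin{cor}\label{cor2}
If $X$ is simply connected and $\LL$ is $5$-jet ample, then $\Gamma$ is the stabilizer of the $r$-spin structure $\phi$.
\end{cor}

\subsection{Vanishing cycles and monodromy}
A vanishing cycle is a curve of $C$ that is pinched along a path in $U(X,\LL)$ ending at a general point of the discriminant. Donaldson \cite{D} asked which curves arise in this way. We use two standard facts, valid for very ample $\LL$: the twists about vanishing cycles generate $\Gamma$, and $\Gamma$ permutes the vanishing cycles transitively (see \cite[Chapter 3]{V} and \cite[Section 1.1]{B}).

The main new step is Proposition \ref{push}. Moving a marked point around $X$ shows that the monodromy of pointed curves contains all point pushes along $\ker\psi$. We apply this to curves with a triple point, and then trade the marked point for one foot of a handle in the Milnor fibre of the triple point.

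\subsection{Existing work and remaining questions}
Banerjee \cite{B} showed that $\Gamma$ preserves $i_*:\pi_1C\to G$ up to conjugacy, and that it has infinite index if $G$ is infinite and torsion-free or if $H^1(X,\QQ)\ne0$. He asked when the index is finite for large powers of $\LL$. Corollary \ref{cor1} answers this. The action on character varieties is the subject of \cite{B2}.

The group $\Gamma$ has been computed for toric surfaces \cite{CL,S} and for complete intersections \cite{BS1}. The strongest previous result is due to Banerjee and Salter \cite{BS2}. They prove Corollary \ref{cor2} when $\LL$ is the product of a $6$-jet ample bundle and a very ample one, so in particular $7$-jet ample. Their argument needs $\pi_1X=1$, and we do not use it. The homological analogue of Theorem \ref{main} is Janssen's theorem \cite{J}.

Several of our tools come from this literature. Implanting a plane curve singularity in $|\LL|$ is from \cite{B,BS2}. Pushing a curve of winding number $-1$ is from \cite{S}, and passing between disjoint subsurfaces of genus two is from \cite{CS2}. Section \ref{finite} adapts arguments of \cite{DT,P}.

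For general $G$ we do not describe $\Gamma$ as the kernel of an invariant. We also do not know the best ampleness hypothesis. It cannot be $2$-jet ampleness, because curves of bidegree $(2,n)$ in $\PP^1\times\PP^1$ are hyperelliptic.

\begin{qn}
Does Theorem \ref{main} hold for $3$-jet ample bundles? For which groups $G$ does Theorem \ref{poly} hold?
\end{qn}

\section{Containment}
From now on $\LL$ is $5$-jet ample, and curves on topological surfaces are simple and closed. The \emph{holonomy} of a loop is its image in $G$.

\begin{prop}\label{contain}
The group $\Gamma$ preserves $\psi$ up to conjugacy, and every vanishing cycle $v$ satisfies $\psi(\vec v)=1$.
\end{prop}
\begin{proof}
Lift a loop in $U(X,\LL)$ to a loop of sections. Adjunction then gives a homotopy from $UC\to P$ to its composite with the monodromy. In the local model $xy=t$ of a node, the Hamiltonian vector field corresponds to a constant section of $P$. The tangent vector of the vanishing cycle is a constant multiple of this field, so $\vec v$ is contractible in $P$.
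\end{proof}

A connected subsurface is \emph{null} if its holonomy is trivial. A \emph{handle} is a subsurface of genus one with one boundary component. A \emph{block} is a null subsurface of genus two with one boundary component. A \emph{$(-1)$-curve} is an oriented nonseparating null curve with $\phi=-1$.

On a null subsurface with boundary, $\phi$ is the reduction mod $r$ of the winding number function of a framing. So it has the usual properties there \cite[Section 2]{CS2}. Namely $\phi(T_ac)=\phi(c)+\langle c,a\rangle\phi(a)$, and the winding numbers of the boundary components of a subsurface, oriented with the subsurface on the left, add up to its Euler characteristic. In particular, a curve dual to a $(-1)$-curve can be given any winding number by twisting about it.

\begin{lem}\label{exist}
Every null handle contains an admissible curve, and every block contains a $(-1)$-curve. The same holds for the integer winding numbers of a framing.
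\end{lem}
\begin{proof}
In a handle, twisting carries out the Euclidean algorithm on the winding numbers of two dual curves. In a block, take admissible curves in two disjoint handles. Their band sum has winding number $\pm1$.
\end{proof}

Let $m$ be an oriented nonseparating curve in a surface $\Sigma$. Cut along $m$ and cap the left copy of $m$ with a disc $O$, to get $\Sigma_m^+$. Pushing $O$ along framed loops and then regluing defines a homomorphism
$$\Push_m:\pi_1(U\Sigma_m^+)\to\Mod(\Sigma),\qquad \Push_m(z)=T_m^{\pm1}$$
(see \cite[Section 4.2]{FM}). It has the following properties.
\begin{enumerate}
\item[(P1)] If $a$ is a curve in $\Sigma_m^+$, then $\Push_m$ sends each conjugate of $\vec a$ to a product $T_{a'}T_{a''}^{-1}$. Here $a',a''$ are disjoint from $m$ and isotopic to $a$ in $\Sigma_m^+$.
\item[(P2)] The image of $\Push_m$ is transitive on the curves dual to $m$. Indeed these are arcs from $O$ to the other copy of $m$, and any two such arcs are isotopic if $O$ may move.
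\item[(P3)] If $m$ is null, holonomy is defined on $\Sigma_m^+$. Then $\Push_m(\gamma)$ preserves the holonomy of loops disjoint from $m$, and multiplies that of a dual of $m$ by the holonomy of $\gamma^{\pm1}$. If $m$ is a $(-1)$-curve, then $\psi$ extends over $O$ and the same holds for $\psi$.
\end{enumerate}
Suppose a handle has null meridian $m$, and that some subsurface disjoint from it has holonomy all of $G$. By (P3), pushing $m$ through that subsurface gives the longitude any holonomy we like, and changes no holonomy outside the handle. We call this \emph{loading} the handle. Deleting null handles from a surface does not change its holonomy group.

\section{Infinite index}
\begin{prop}\label{infinite}
The index of $\Gamma$ in $\Mod(C)$ is at least $|G|$.
\end{prop}
\begin{proof}
The curve $C$ contains a null handle, for example in the subsurface $R$ of the next section. Load it with each element of $G$ in turn. This gives $|G|$ homomorphisms in the $\Mod(C)$-orbit of $i_*$. They agree, and are onto, on the complement of the handle. So an element conjugating one to another is central, and they are pairwise nonconjugate. By Proposition \ref{contain}, $\Gamma$ fixes the conjugacy class of $i_*$.
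\end{proof}

\section{$\Gamma(X,\LL)$ contains a push subgroup}
We use three known results.
\begin{itemize}
\item (Zariski) If $U\subseteq\PP^N$ is Zariski open and $u\in U$, then $\pi_1(\ell\cap U)\to\pi_1U$ is onto for a general line $\ell$ through $u$.
\item (Nori \cite[Lemma 1.5]{N}) Let $E\to Z$ be a smooth surjective morphism of smooth irreducible varieties, with irreducible fibres. For a general fibre $F$, the sequence $\pi_1F\to\pi_1E\to\pi_1Z\to1$ is exact.
\item (Portilla Cuadrado--Salter \cite[Theorems A and B]{PS}) Consider an isolated plane curve singularity, not of type $A$ or $D$, whose Milnor fibre $R$ has genus at least $5$. Let $\xi$ be the Hamiltonian framing of $R$. The geometric monodromy group is the stabilizer $\Mod(R)[\xi]$ of $\xi$ up to homotopy rel $\partial R$. The vanishing cycles are the nonseparating curves of $\xi$-winding number zero.
\end{itemize}

Fix $p\in X$, coordinates $x,y$ at $p$, and a local trivialization of $\LL$. Each section $s$ then has a Hamiltonian vector field on its zero locus $C_s$ near $p$. Its winding numbers reduce to $\phi$ mod $r$. By jet ampleness and Bertini's theorem there is a section $s_5$ with an ordinary quintuple point at $p$ and no other singular point. Choose also $s_4$ with an ordinary quadruple point at $p$, and let $\ell$ be the pencil $s_5+\tau s_4$.

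Let $\BB$ be a Milnor ball for $s_5$. Choose $\tau_0>0$ so small that, for $|\tau|\le\tau_0$, the members of $\ell$ are smooth outside $\BB$ and transverse to $\partial\BB$. The members with $|\tau|\ge\tau_0$ form a compact family of ordinary quadruple points, so they have a common Milnor ball $\BB'\subseteq\BB$. Hence every line $\ell'$ close to $\ell$ is a union of two discs $D_0$ and $D_\infty$ with these properties:
\begin{itemize}
\item over $D_0$ the curves form a trivial bundle outside $\BB$;
\item over $D_\infty$ they meet $\partial\BB'$ in a trivial bundle of links.
\end{itemize}
Our basepoint $C$ will be a smooth curve close to the member $\tau=\tau_0$. Put $R=C\cap\BB$ and $R'=C\cap\BB'$. These are null subsurfaces of genus $6$ and $3$, bounded by the $(5,5)$ and $(4,4)$ torus links. Let $\xi$ be the Hamiltonian framing of $R$.

\begin{lem}\label{local}
The group $\Gamma$ contains $\Mod(R)[\xi]$, and the nonseparating curves of $R$ with $\xi$-winding number zero are vanishing cycles. Moreover $\Gamma$ is generated by $\Mod(R)[\xi]$ and elements supported outside $R'$.
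\end{lem}
\begin{proof}
Since $\LL$ is very ample, we can add a general small affine function to a local equation of $s_5$, in suitable coordinates, while staying in $|\LL|$. This is a Morsification, and its twists generate the geometric monodromy group. So the first sentence follows from \cite{PS}.

By Zariski's theorem, $\Gamma$ is generated by the monodromies of loops in $D_0$ and loops in $D_\infty$, for a general $\ell'$ through $C$ close to $\ell$. A loop in $D_0$ has monodromy supported in $R$. A loop in $D_\infty$ has monodromy $f_{\rm in}f_{\rm out}$, with the factors supported inside and outside $R'$. Lift each disc to a family of sections. Their Hamiltonian fields show that the part supported in $R$ or $R'$ preserves $\xi$ rel boundary.
\end{proof}

\begin{prop}\label{push}
There is a nonseparating curve $b\subseteq R$ of $\xi$-winding number $-1$ such that $\Push_b(\gamma)\in\Gamma$ for all $\gamma\in\pi_1(UC_b^+)$ with $\psi(\gamma)=1$.
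\end{prop}
\begin{proof}
\emph{Step 1: curves with a triple point.} Let $W$ be the affine space of sections congruent to $x^3+y^3$ modulo $\mathfrak m_p^4$. Those with no singular point besides $p$ form a Zariski open set $W^\circ$. For $s\in W^\circ$, let $C_s^\circ$ be the normalization of $C_s$ with the three points over $p$ replaced by boundary circles. The tangent cone is fixed, so these surfaces form a bundle over $W^\circ$ with trivialized boundary.

A small smoothing of $C_s$ is $C_s^\circ\cup S$, where $S$ is the Milnor fibre of $x^3+y^3$. A loop in $W^\circ$ can be smoothed uniformly, so its monodromy, extended by the identity on $S$, lies in $\Gamma$. The surface $S$ is a torus with three holes. Its framing is dual to the holomorphic form on the Fermat cubic, so it extends over the holes. Thus each boundary component has winding number $-1$, with $S$ on the left.

For $q\ne p$ put $W_q^\circ=\{s\in W^\circ:s(q)=0\}$. The sections vanishing to order $4$ at $p$ generate $1$-jets at $q$, and separate $q$ from the other points of $X\setminus p$. So $W^\circ_q$ is nonempty, by Bertini's theorem. Let
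$$\mathcal Y=\{(s,q,\omega): q\in X\setminus p,\ s\in W_q^\circ,\ \omega\in P_q\}.$$
This is an open subset of an affine bundle over $P|_{X\setminus p}$, and it meets every fibre. By Nori's lemma, for general $q$ we have an exact sequence
$$\pi_1W_q^\circ\to\pi_1\mathcal Y\to\hat G\to1.$$

By adjunction $\omega$ is a tangent vector of $C_s$ at $q$. So $\pi_1\mathcal Y$ has a monodromy representation to $\Mod(C_s^\circ,O_q)$, the mapping class group fixing a small disc $O_q$ around $q$. The fibre of $\mathcal Y\to W^\circ$ is $U(C_s\setminus p)$, and on this fibre the representation is disc pushing. We conclude:
\begin{itemize}
\item[$(*)$] The push of $O_q$ along any element of $\ker(\psi|\pi_1UC_s^\circ)$ is the monodromy of a loop in $W_q^\circ$.
\end{itemize}

Fix $e\in W$. If $q$ tends to $p$ in a direction where $x^3+y^3\neq0$, then $s_k(q)/e(q)\to0$ for $k=4,5$. The sections $s_k-(s_k(q)/e(q))e$ therefore span a line close to $\ell$ in the projective closure of $W_q^\circ$. Fix such a general $q\in\BB'$, and perturb the line to a general line $\ell'$ of that projective space. Take $s\in\ell'$ near $\tau_0$, let $C$ be a small smoothing of $C_s$, and write $C^\circ=C_s^\circ$. By Zariski's theorem, $\pi_1W_q^\circ$ is generated by loops in $D_0$ and loops in $D_\infty$.

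The surfaces $R\setminus S$ and $R'\setminus S$ are connected. Otherwise $C_s\cap\BB$ or $C_s\cap\BB'$ would split into two curves meeting only at $p$, with intersection number at most $2$. But their boundaries would have linking number at least $3$. It follows that $C^\circ$ is connected and that $R\setminus S$ has genus $3$. Let $b$ be a boundary component of $S$. It is nonseparating in $R'$.

\emph{Step 2: trading $q$ for $b$.} We have $C^\circ\subseteq C_b^+$, and $\xi$ extends over the capping disc $O$. Choose an isotopy of $C_b^+$, supported in $(R')_b^+$, which carries $O$ to $O_q$ and matches the framings on these discs. There are now two homomorphisms
$$j,\iota:\Mod(C^\circ,O_q)\to\Mod(C).$$
The map $j$ extends by the identity over $S$. The map $\iota$ extends by the identity to $C_b^+$, identifies $O_q$ with $O$ by the isotopy, and reglues along $b$. They agree on classes supported outside $R'$, and $\iota$ takes the push of $O_q$ along $\gamma$ to $\Push_b(\gamma)$.

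Let $f$ be the monodromy of one of our generators of $\pi_1W_q^\circ$. We claim that $\iota(f)\in\Gamma$. Write $f=f_{\rm in}f_{\rm out}$ as in Lemma \ref{local}, with $f_{\rm out}=1$ for a loop in $D_0$. The Hamiltonian fields of the sections in the loop give a homotopy from $\xi$ to $f_{\rm in}(\xi)$, on $R\setminus S$ or on $R'\setminus S$. This homotopy is constant on $\partial S$ and on $O_q$. The sections in the loop are scalar multiples of sections that extend over $D_0$ or $D_\infty$. So on the outer boundary the homotopy is a rotation, through the same number of turns on every component.

For both $j$ and $\iota$, the homotopy extends by a constant one over the rest of $R$ or $R'$. Following it by the opposite rotation of all tangent vectors gives a homotopy rel boundary. Hence $j(f_{\rm in})$ and $\iota(f_{\rm in})$ lie in $\Mod(R)[\xi]\subseteq\Gamma$. Since $j(f)\in\Gamma$, we get
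$$\iota(f)=\iota(f_{\rm in})\,j(f_{\rm in})^{-1}j(f)\in\Gamma.$$
Let $Q=\Push_b^{-1}(\Gamma)$. By $(*)$, the group $Q$ contains $\ker(\psi|\pi_1UC^\circ)$.

\emph{Step 3: from $C^\circ$ to $C_b^+$.} Up to a final disc, $C_b^+$ is obtained from $C_0=C^\circ$ by attaching bands inside $R_b^+$. Let $C_k$ be the $k$th stage, $R_k=C_k\cap R_b^+$, and $K_k=\ker(\psi|\pi_1UC_k)$. We assume $K_k\subseteq Q$ and prove $K_{k+1}\subseteq Q$.

By Lemma \ref{exist} there is a nonseparating $d\subseteq R_0$ of $\xi$-winding number $-1$. Choose $c\subseteq R_{k+1}$ dual to $d$ and running once over the new band. After twisting about $d$ we may assume that $c$ has $\xi$-winding number zero. Then $T_c\in\Gamma$, so $Q$ is invariant under $T_c$.

The group $K_{k+1}$ is generated by $K_k$ and the loops $\gamma\vec c\gamma^{-1}$, where $\gamma$ is a path in $UC_k$ ending on $d$ next to $c$. The surface $R_k\setminus c$ is connected and $R_k$ is null. So after changing $\gamma$ by an element of $K_k$, we may assume that $\gamma$ avoids $c$. Let $d'$ be a lift of $d$ with $\psi(d')=1$. Then $Q$ contains $\gamma d'\gamma^{-1}$, and also its image $\gamma\vec c^{\,\pm1}d'\gamma^{-1}$ under $T_c$. Hence $Q$ contains $\gamma\vec c\gamma^{-1}$.
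\end{proof}

\section{The set of vanishing cycles}
\begin{defn}
A $(-1)$-curve $b$ is \emph{good} if it is dual to a vanishing cycle and $\Push_b(\ker\psi)\subseteq\Gamma$. A block is \emph{good} if it contains a good curve.
\end{defn}

The group $\Gamma$ preserves goodness. The curve of Proposition \ref{push} is good, since by twisting about it we find a dual in $R$ of $\xi$-winding number zero.

\begin{lem}\label{dual}
Let $b$ be good. Every admissible curve dual to $b$ is a vanishing cycle, and every $(-1)$-curve dual to $b$ is good.
\end{lem}
\begin{proof}
Let $c,c'$ be null duals of $b$ with the same winding number and the same sign of intersection with $b$. By (P2), $c'=\Push_b(\gamma)c$ for some $\gamma$. By (P3), $\psi(\gamma)=1$. So $c$ and $c'$ lie in one $\Gamma$-orbit.

Let $w$ be a vanishing cycle dual to $b$. Taking $c=w$ proves the first claim. The curves $T_w^{\pm1}(b)$ are good and dual to $b$, with opposite signs. Taking $c$ to be one of them proves the second.
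\end{proof}

\begin{lem}\label{block}
Let $E$ be a good block. Every block disjoint from $E$ is good. Every admissible curve in a null handle disjoint from $E$ is a vanishing cycle.
\end{lem}
\begin{proof}
Let $b\subseteq E$ be good, and let $a$ be a nonseparating curve in the other block or handle. Join the two subsurfaces by a band. The result is null and contains a curve $c$ dual to both $a$ and $b$. After twisting about $b$ we may assume $\phi(c)=-1$. By Lemma \ref{dual}, $c$ is good. Now apply Lemma \ref{dual} to $c$, with $a$ a $(-1)$-curve or an admissible curve.
\end{proof}

\begin{prop}\label{closed}
An admissible curve dual to a vanishing cycle is a vanishing cycle.
\end{prop}
\begin{proof}
Let $E_1\subseteq R$ be a block containing the curve of Proposition \ref{push}. The surface $R\setminus E_1$ has genus $4$. By Lemma \ref{exist} it contains a curve $v$ of $\xi$-winding number $0$ and a curve of $\xi$-winding number $-1$, lying in disjoint handles. Twisting a common dual about the latter gives a dual $w$ of $v$ with $\xi$-winding number $0$. Let $H$ be the handle spanned by $v$ and $w$, and let $E_2\subseteq R$ be a block disjoint from $E_1\cup H$. Both blocks are good, and $v$ is a vanishing cycle. By transitivity it suffices to treat an admissible curve $a$ dual to $v$.

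By (P2) and (P3), $a=\Push_v(\gamma)w$ for a framed loop $\gamma$ of trivial holonomy. Let $N=C_v^+\setminus(E_1\cup E_2)$. The blocks are null. So the framed loops of trivial holonomy are generated by those lying in $N$, together with the conjugates of loops in $E_1$ or $E_2$ by paths in $N$. Each of these generators avoids $E_1$ or avoids $E_2$. Write $\gamma=\gamma_1\cdots\gamma_n$ as a product of such generators, and put $f_k=\Push_v(\gamma_1\cdots\gamma_k)$.

Each $f_k$ preserves holonomy, so $f_k(E_1)$ and $f_k(E_2)$ are disjoint blocks. One of them is unchanged in passing from $k-1$ to $k$. By Lemma \ref{block} and induction, both are good for every $k$. Finally $a$ lies in the null handle $f_n(H)$, which is disjoint from $f_n(E_1)$. So $a$ is a vanishing cycle by Lemma \ref{block}.
\end{proof}

We will use the following theorem of Putman \cite[Theorem D]{P}. Let $F$ be a surface of genus $g$. Consider the complex whose vertices are isotopy classes of embeddings of a surface of genus $k$ with one boundary component, and whose simplices are disjoint collections. It is $\frac{g-2k-1}{k+1}$-connected. The same holds for the complex $\mathcal{TS}_k(F,I)$ in which each subsurface is tethered by an arc to a given interval $I\subseteq\partial F$.

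\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal V$ be the set of nonseparating curves of $R$ with $\xi$-winding number zero. They are admissible vanishing cycles, so all vanishing cycles are admissible. By Proposition \ref{closed} the vanishing cycles form a union of components of $\Ac(C)$.

Two members of $\mathcal V$ in disjoint handles of $R$ have a common dual in $\mathcal V$. To find it, twist a common dual about a curve of $\xi$-winding number $-1$ in a block disjoint from both handles. Every handle of $R$ contains a member of $\mathcal V$, and the complex of handles of $R$ is connected. So $\mathcal V$ lies in a single component $\mathcal C$. Choose $v_0\in\mathcal V$ inside $R'$. Each generator in Lemma \ref{local} sends $v_0$ into $\mathcal V$, and so preserves $\mathcal C$. By transitivity, $\mathcal C$ contains every vanishing cycle.

Suppose a subgroup of $\Gamma$ contains the twists about a vertex $a$ and about all its neighbours. If $a'$ is a neighbour, the subgroup contains $T_aT_{a'}$, which takes $a$ to $a'$. So the same property holds at $a'$. Since $\mathcal C$ is connected, the statement about generators follows.
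\end{proof}

\section{Virtually polycyclic groups and finite index}\label{finite}
In this section $G$ is virtually polycyclic, and \emph{large} means of large genus in terms of $G$.

\begin{lem}\label{pigeon}
There is an $h$ such that every homomorphism to $G$ from the fundamental group of a genus $h$ surface with one boundary component is trivial on some handle.
\end{lem}
\begin{proof}
For $G=\ZZ$ the homomorphism is a multiple of the intersection number with a curve, so $h=2$ works. Let $|G|=n$; we follow \cite[Section 6.15]{DT}. In genus $n$, take standard loops $a_1,\dots,a_n$ around the meridians. By the pigeonhole principle some $a_j\cdots a_k$ is null, and it is a nonseparating simple curve. In genus $n^2$ we thus find $n$ disjoint handles with null meridians. The same argument applied to their longitudes gives a null curve dual to one of these meridians.

If the lemma holds for $N$ with $h_1$ and for $G/N$ with $h_2$, then it holds for $G$ with $h_1h_2$. Indeed, we can band together $h_1$ disjoint handles that are trivial in $G/N$. Now induct along a subnormal series.
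\end{proof}

Put $k=2h$. Every subsurface of genus $k$ then contains a block.

\begin{proof}[Proof of Theorem \ref{poly}(1)]
An admissible curve lies in a null handle $H$. For $g\ge2k+1$, Putman's theorem gives a sequence of genus $k$ subsurfaces, each disjoint from the next, with the first disjoint from a good block and the last disjoint from $H$. Choose a block in each and apply Lemma \ref{block}. For trivial $G$ we have $k=2$, and $g\ge6$ holds because $R\subseteq C$.
\end{proof}

For part (2), consider any surface $F$ with one boundary component, equipped with a homomorphism $\psi:\pi_1UF\to\hat G$ taking the fibre class to $z$. Let $M(F)\subseteq\Mod(F)$ be the stabilizer of $\psi$. Let $\Lambda(F)$ be the normal subgroup generated by the twists about admissible curves, and put $A(F)=M(F)/\Lambda(F)$. We write $\bs$ for boundary connected sum. A parametrized null handle is \emph{standard} if its meridian and longitude have winding numbers $-1$ and $0$. By Lemma \ref{exist}, every block contains one.

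\begin{lem}\label{stable}
If $F'$ is large and $H$ is standard, then $A(F')\to A(F'\bs H)$ is an isomorphism.
\end{lem}
\begin{proof}
Put $F=F'\bs H$. Let $\Xc\subseteq\mathcal{TS}_1(F,I)$ be the full subcomplex on the standard handles. Each simplex is ordered by the positions of its tethers along $I$. Choosing a standard tethered handle inside each vertex gives a simplicial map $\pi:\mathcal{TS}_k(F,I)\to\Xc$.

We show that $\Xc$ is simply connected. Given a loop $(x_n)$ in $\Xc$, choose vertices $y_n$ of $\mathcal{TS}_k$ disjoint from $x_n$ and $x_{n+1}$, and tethered to the right of both. By Putman's theorem we can join $y_{n-1}$ to $y_n$ by a path in the complement of $x_n$. This gives a loop in $\mathcal{TS}_k(F,I)$ whose image under $\pi$ is homotopic to $(x_n)$. That loop is contractible, again by Putman's theorem. Connectedness is proved in the same way.

For an edge $x<x'$, the half twist exchanging the two handles takes $x$ to $x'$. It is supported in a null subsurface, and preserves an integer framing that lifts $\phi$ and has the same values on both handles. Enlarge this subsurface to a null one of genus $5$. In genus at least $5$, the stabilizer of a framing rel boundary is generated by twists about nonseparating curves of winding number zero \cite[Theorem B and its proof]{CS2}. So the half twist lies in $\Lambda(F)$. By connectedness, $M(F)$ is transitive on vertices. Repeating this in the complements of one and of two vertices shows that it is transitive on edges and on triangles.

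Take a triangle $x_1<x_2<x_3$ with $x_1=H$, and let $\sigma_1,\sigma_2$ be the half twists of its consecutive edges. The stabilizer of $x_1$ is $M(F')$, and $\sigma_2\in\Lambda(F')$. We apply Brown's presentation for a group acting on a simply connected complex \cite{Br}. It says that $M(F)$ is generated by $M(F')$ and $\sigma_1$, subject to one set of relations for the edge and one relation for the triangle. These are that $\sigma_1$ commutes with the stabilizer of $(x_1,x_2)$, and that $\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2$.

Hence $M(F')\to A(F')$ extends to $M(F)$ by sending $\sigma_1$ to $1$. An admissible curve of $F$ and its null dual are disjoint from some vertex of $\Xc$. So every admissible twist of $F$ is conjugate to one of $F'$, and the extension kills $\Lambda(F)$. It induces the inverse of the map in the statement.
\end{proof}

\begin{lem}\label{abelian}
If $F$ is large and $\psi$ is onto, then $A(F)$ is abelian.
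\end{lem}
\begin{proof}
First, $\ker\psi$ is normally generated by lifts of admissible curves. Let $N$ be their normal closure, and write $F=F_1\bs H_1$ with $H_1$ standard, with meridian $m_1$ and longitude $l_1$. Then $\vec l_1\in N$. Also $z\vec m_1\in N$, because $m_1$ bounds a pair of pants with two admissible curves. If $\gamma\in\pi_1UF_1$ and $\psi(\gamma)=1$, then $\Push_{m_1}(\gamma)l_1$ is admissible, and its lift is congruent to $\gamma^{\pm1}$ modulo $\vec l_1$ and $z\vec m_1$. So $N=\ker\psi$.

Next let $H$ be a handle whose meridian $m$ is a $(-1)$-curve, and whose longitude is arbitrary. We claim that $A(F)\to A(F\bs H)$ is an isomorphism. By (P3), some $\Push_m(\gamma)$ with $\gamma\in\pi_1UF$ changes $\psi$ to a homomorphism for which $H$ is standard, without changing it on $F$. For $f\in M(F)$ we have
$$\Push_m(\gamma)^{-1}f\,\Push_m(\gamma)=\Push_m(\gamma^{-1}f(\gamma))\,f,\qquad\psi(\gamma^{-1}f(\gamma))=1.$$
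By the first paragraph and (P1), the push on the right is a product of admissible twists. So the claim follows from Lemma \ref{stable}.

Now let $F'$ be arbitrary. Give its mirror image $F''$ the mirror holonomy. The doubles of a system of arcs cutting $F'$ into a disc form a cut system of null curves in $F'\bs F''$. We may change $\psi$ on $F''$ by any class in $H^1(F'',\ZZ/r)$, so we can make all of these $(-1)$-curves. Then $F'\bs F''$ is a sum of handles as in the claim. Construct $F'''$ from $F''$ in the same way. In the sequence
$$A(F)\to A(F\bs F')\to A(F\bs F'\bs F'')\to A(F\bs F'\bs F''\bs F'''),$$
both composites of two consecutive maps are isomorphisms. So all three maps are. By symmetry $A(F)\to A(F'\bs F)$ is an isomorphism too. Taking $F'=F$, we see that $A(F\bs F)\cong A(F)$ equals each of two commuting subgroups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}(2)]
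By part (1), $\Gamma$ is the image of $\Lambda(C^1)$. Let $F_n$ be the sum of $C^1$ with $n$ standard handles. The fibre of $\theta$ is aspherical. So the space of $\theta$-structures on $F_n$, fixed on the boundary, has contractible components, indexed by homomorphisms $\psi$. The component of the moduli space of $\theta$-surfaces that contains $F_n$ is therefore $BM(F_n)$.

Galatius and Randal-Williams \cite[Theorem 1.5]{GRW} prove the following for any $\theta$ with connected base $B$. Take the moduli space of $\theta$-surfaces with given nonempty boundary whose map to $B$ is onto on $\pi_1$. Stabilize it by null handles containing two dual curves of winding number $\pm1$. Then its map to $\Omega^\infty MT\theta$ is a homology isomorphism. Standard handles are of this kind, so $\varinjlim H_1(M(F_n))\cong\pi_1MT\theta$.

By Lemmas \ref{stable} and \ref{abelian}, $A(C^1)$ is the quotient of this limit by the classes of admissible twists. These are all conjugate to admissible twists of $C^1$, so they generate $\Theta$.
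\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
For $n\gg0$ the bundle $\LL^{\otimes n}$ is $5$-jet ample and $g\ge g_0$. If $G$ is infinite, apply Proposition \ref{infinite}. If $G$ is finite, the image of $\pi_2X$ has finite index in $H_2(X)$. The adjoint bundle has degree $2g-2\ne0$ on $C$, so $r\ne0$ and $\hat G$ is finite. Thus $M$ has finite index in $\Mod(C^1)$ and is finitely generated. Also $\theta$ is a rational homology equivalence, so $\pi_1MT\theta\otimes\QQ=H_3(B,\QQ)=0$. By Theorem \ref{poly}(2), the group $\Lambda(C^1)$ has finite index in $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
In genus at least $5$, the stabilizer of an $r$-spin structure is generated by the twists about admissible curves \cite{CS1}. Apply Theorem \ref{poly}(1).
\end{proof}

\section{Admissible curves that are not vanishing cycles}
Write $\Delta=\langle t_1,t_2\mid t_1^3,t_2^7,(t_1t_2)^2\rangle$. It is a cocompact Fuchsian group, and each $t_j$ generates it normally. Choose a torsion-free normal subgroup of finite index, with quotient $\bar\Delta$, and let $Z_1$ be the corresponding Riemann surface. By Serre's construction, $\bar\Delta$ acts freely on a simply connected smooth projective variety $Z_2$. Then $(Z_1\times Z_2)/\bar\Delta$ has fundamental group $\Delta$. A general complete intersection surface in its square has fundamental group $\Delta\times\Delta$.

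Now let $X$ be any surface with $G=\Delta\times\Delta$. Collapse a handle of $R$ to a point. This gives a closed surface $\Sigma$ of genus $g-1$, with a surjection $\kappa=(\kappa_1,\kappa_2):\pi_1\Sigma\to G$. Call two homomorphisms $\pi_1\Sigma\to G$ \emph{related} if, after one null handle is added, they differ by a mapping class and a conjugation. We will find a homomorphism related to $\kappa$ that kills no essential simple closed curve.

The surface $\Sigma$ has disjoint null handles $H_0,H_1,H_2,H_3$. Load $H_0$ so that its longitude $\delta$ has holonomy $(t_1,t_2)$, and continue to write $\kappa$ for the result. Let $Y$ be $\Sigma$ cut along $\delta$.

\begin{prop}\label{related}
For all $f_1,f_2\in\Mod(Y)$, the homomorphism $(\kappa_1f_1,\kappa_2f_2)$ is onto and is related to $\kappa$.
\end{prop}
\begin{proof}
Its image maps onto both factors and contains $(t_1,t_2)$. So it contains $(t_1,1)$, $(1,t_2)$ and their normal closures, and it is all of $G$.

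For the second claim we may take $f_1=1$. Let $\mathcal H$ be the group of those $f\in\Mod(Y)$ such that $(\kappa_1,\kappa_2f'f)$ is related to $(\kappa_1,\kappa_2f')$ for all $f'\in\Mod(Y)$. We first show that $T_c\in\mathcal H$ whenever $c\subseteq Y$ and $\kappa_1(c)^3=1$. This is clear if $\kappa_1(c)=1$.

Otherwise put $t=\kappa_1(c)$, which is conjugate to $t_1^{\pm1}$. Start from $(\kappa_1,\kappa_2f')$ and add a null handle next to $c$. Load it so that its meridian $m$ has holonomy $(t,1)$ and its longitude is null. Push one side of $m$ once around $c$. This inserts the holonomy of $m^{\pm1}$, which commutes with that of $c$, into each loop of $\Sigma$ at each crossing with $c$. So the homomorphism on $\Sigma$ becomes $(\kappa_1T_c^{\pm1},\kappa_2f')$. After twisting about $m$, the longitude has holonomy $(1,u)$ for some $u\in\Delta$.

We now make the extra handle null again without changing the homomorphism on $\Sigma$. The boundary of the handle is null. So sliding the whole handle around $\Sigma$ conjugates its holonomy by any element of $G$ and changes nothing else. We can thus place it next to $\delta$, with meridian $(t_1^{\pm1},1)$ and longitude $(1,u')$, where $u'$ is any conjugate of $u$. Push one side of $m$ three times around $\delta$. This inserts $(t_1^{\pm3},1)=1$ into the loops crossing $\delta$. After twisting about $m$, it multiplies $u'$ by $t_2^{\pm3}$, with the sign given by the direction of the push. The conjugates of $t_2^3$ generate $\Delta$, so by repeating this we reach $u=1$. The longitude is now null, and loading makes the meridian null as well. So $(\kappa_1T_c^{\pm1},\kappa_2f')$ is related to $(\kappa_1,\kappa_2f')$. Composing with $T_c^{\mp1}$ shows that $T_c\in\mathcal H$.

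It remains to show that these twists generate $\Mod(Y)$. Let $m_j,l_j$ be the meridian and longitude of $H_j$, and put $Y^+=Y_{m_1}^+$. Let $N\subseteq\pi_1Y^+$ be the normal closure of the simple curves $c$ with $\kappa_1(c)^3=1$. It contains $m_2$ and $l_2$. It also contains each $\gamma\in\pi_1(Y^+\setminus H_2)$ with $\kappa_1(\gamma)^3=1$, as one sees from the simple curve $\Push_{m_2}(\gamma)l_2$. These $\gamma$ generate $\pi_1(Y^+\setminus H_2)$, because that group maps onto $\Delta$. So $N=\pi_1Y^+$.

By (P1), $\mathcal H$ contains the whole image of $\Push_{m_1}$. By (P2), it contains the twists about $m_1$ and about all its duals in $Y$. The graph of nonseparating curves of $Y$, with duals joined by an edge, is connected, and their twists generate $\Mod(Y)$ \cite[Chapter 4]{FM}. The last paragraph of the proof of Theorem \ref{main} now gives $\mathcal H=\Mod(Y)$.
\end{proof}

Let $Z$ be a handle containing $\delta$ and a dual curve $\eta$. Let $\Pc$ be a pants decomposition of $\Sigma\setminus Z$, including $\partial Z$. We call $\lambda:\pi_1\Sigma\to\Delta$ \emph{nondegenerate} for $\Pc$ if:
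\begin{itemize}
\item the curves of $\Pc$ have hyperbolic images;
\item each pair of pants has nonelementary image;
\item $t=\lambda(\delta)$ has order $3$ or $7$, $y=\lambda(\eta)$ has infinite order, and they generate a free product $\langle t\rangle*\langle y\rangle$.
\end{itemize}

\begin{lem}\label{nondeg}
There are $Z$, $\Pc$ and $f_1,f_2\in\Mod(Y)$ such that each $\kappa_jf_j$ is nondegenerate for $\Pc$.
\end{lem}
\begin{proof}
Let $\eta$ be a band sum of $m_0$ and $l_3$. Fix $j$. By loading $H_3$ we can make $\kappa_j(\eta)$ a large power $y$ of a hyperbolic element. By ping-pong, $t_j$ and $y$ then generate a free product. Define $\Phi:\pi_1\Sigma\to\Delta*F_2$ like this modified $\kappa_j$, except that $l_1,l_2$ go to a basis of the free group $F_2$. By loading $H_1$ and $H_2$, we see that the composite of $\Phi$ with any retraction to $\Delta$ has the form $\kappa_jf$ with $f\in\Mod(Y)$.

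Abelianizing $F_2$ gives a map $\alpha:H_1(\Sigma\setminus Z)\to\ZZ^2$. Choose $\Pc$ so that all its curves except $\partial Z$ are nonseparating. The cuffs of each pair of pants not adjacent to $Z$ then span an isotropic plane in homology. The integral symplectic group is Zariski dense. So after moving $\Pc$ by a mapping class of $\Sigma\setminus Z$, we may assume that $\alpha$ is injective on these planes and nonzero on each curve except $\partial Z$.

Every curve of $\Pc$ now has image of infinite order under $\Phi$. Each pair of pants has cuffs $c,c'$ such that $\alpha(c)\ne0$ and either $\alpha(c')$ is independent of $\alpha(c)$ or $c'=\partial Z$. Two commuting elements of $\Delta*F_2$, one of which is not conjugate into $\Delta$, are powers of a common element. Hence $[\Phi(c)^{42},\Phi(c')^{42}]\ne1$.

A nonelementary hyperbolic group with no nontrivial finite normal subgroup satisfies no nontrivial mixed identity. Consequently any finite set of nontrivial elements of $\Delta*F_2$ survives under some retraction to $\Delta$ \cite[Section 5]{HO}. Apply this to the commutators above and to the $42$nd powers of all cuffs. Torsion in $\Delta$ has order dividing $42$, so the resulting homomorphism is nondegenerate.
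\end{proof}

Fix a hyperbolic metric on $\Sigma$, and let $T_\Pc$ be the product of the twists about the curves of $\Pc$. The next lemma is a form of Baumslag's lemma.

\begin{lem}\label{twist}
Let $\lambda$ be nondegenerate for $\Pc$ and let $K>0$. For large $n$, every simple closed geodesic $c$ with $\lambda T_\Pc^n(c)=1$ has a segment of length $K$ within distance $1/K$ of a curve of $\Pc$.
\end{lem}
\begin{proof}
A geodesic that does not cross $\Pc$ is a cuff or is nonseparating in $Z$. In the second case it is nonzero in the abelianization of $\langle t\rangle*\langle y\rangle$. So in neither case is it killed, and $c$ crosses $\Pc$. Write
$$c=p_1^{n_1}w_1\cdots p_e^{n_e}w_e,$$
where the $p_j$ are cuffs and each $w_j$ is a chosen representative of an essential simple arc in a complementary piece, up to sliding its endpoints.

The group $\pi_1\Sigma$ acts on $\HH^2$ in two ways, by the metric and by $\lambda$. We claim that the representatives can be chosen so that the following holds in both actions. The two axes of cuffs at the ends of $w$ are distinct, and each projects to the other within a uniformly bounded distance of the corresponding end of $w$.

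Each pair of pants has only finitely many arcs, and there the claim follows from nondegeneracy. For an arc in $Z$, let $w$ be the cutting sequence of a straight segment in the square torus. Apart from a bounded prefix and suffix, $\eta$ occurs in $w$ with only one sign. So the same is true of $y$ in the reduced form of $\lambda(w)$. In powers of $[t,y]$ the signs alternate, so $\lambda(w)$ has bounded overlap with these powers at both ends.

The subgroup $\langle t\rangle*\langle y\rangle$ is finitely generated, hence quasiconvex in $\Delta$. It has no involutions, so within it the stabilizer of the axis of $[t,y]$ is $\langle[t,y]\rangle$. This does not contain $\lambda(w)$, which is nonzero in the abelianization. Finally, distinct translates of finitely many axes have uniformly bounded projections to each other. This proves the claim for $\lambda$, and the argument for the metric action is the same.

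In each action $c$ thus determines a periodic chain of axes $A_j$. The projections of $A_{j-1}$ and $A_{j+1}$ to $A_j$ lie at distance $|n_j|\,\mathrm{length}(p_j)+O(1)$. So there is an $n_0$ such that, if all $|n_j|\ge n_0$, the broken geodesic along the chain is a quasigeodesic and $\lambda(c)\ne1$.

The map $T_\Pc^n$ changes each $n_j$ by $\pm n$. Hence $\lambda T^n_\Pc(c)=1$ forces $|n_j|>n-n_0$ for some $j$. In the metric action the axis of $c$ crosses $A_{j-1}$ and $A_{j+1}$. It therefore runs very close to $A_j$ for a length that tends to infinity with $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $f$ be a large power of a pseudo-Anosov class of $Y$, so that every curve of $\Pc'=f(\Pc)$ crosses every curve of $\Pc$. With $f_1,f_2$ as in Lemma \ref{nondeg}, put
$$\kappa'=(\kappa_1f_1T_\Pc^n,\ \kappa_2f_2f^{-1}T_{\Pc'}^n).$$
Suppose $\kappa'$ kills a simple closed geodesic $c$. By Lemma \ref{twist}, $c$ runs closely along a curve of $\Pc$ and along a curve of $\Pc'$, in each case for a long time. These two curves cross, so for large $n$ the geodesic $c$ crosses itself. Hence for large $n$, $\kappa'$ kills no essential simple closed curve.

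By Proposition \ref{related}, $C$ contains a null handle $H$ whose collapse is $\Sigma$ with holonomy $\kappa'$. By Lemma \ref{exist}, $H$ contains an admissible curve $a$. Cutting $C$ along $a$ and capping both sides gives the same surface with the same holonomy. So $C\setminus a$ contains no null handle. On the other hand, the complement of a vanishing cycle in $R$ contains a null handle, and by transitivity so does the complement of every vanishing cycle. Thus $a$ is not a vanishing cycle.
\end{proof}

\end{document}
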